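\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\F{\mathcal{F}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Capa}{Cap}

\title{Exact moduli of continuity for the local times of systems of non-linear stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ solve a system of $d$ stochastic heat equations on $[0,1]$ driven by space-time white noise. The drift is bounded and measurable, and the diffusion matrix $\sigma$ is bounded, uniformly elliptic and H\"older continuous of any positive order. For $d\le3$ we show that $t\mapsto u(t,x)$ has a jointly continuous local time, and we find its exact local and uniform moduli of continuity in time, constants included. The Sobolev index $(4-d)/2$ is shown to be critical when $\sigma$ is regular enough. For $d\ge4$ the occupation measure is almost surely singular. We deduce this from a bound on hitting probabilities by logarithmic capacity, which is sharp in dimension $4$ for $u(\cdot,x)$ and in dimension $6$ for the whole field. The proofs rest on a conditional local limit theorem and use no Malliavin calculus.
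\end{abstract}

\section{Introduction and main results}

Let $u=(u_1,\dots,u_d)$ be a solution of the system
\begin{equation}\label{SHE}
\partial_tu(t,x)=\partial_x^2u(t,x)+b(u(t,x))+\sigma(u(t,x))\dot W(t,x),\qquad t>0,\ x\in[0,1],
\end{equation}
with $u(0,\cdot)=0$ and Neumann boundary conditions, where $\dot W$ is an $\R^d$-valued space-time white noise. The notion of solution is made precise in Section~\ref{sec:she}. The following hypotheses are in force throughout.

\smallskip
\noindent\textbf{A1}\; The function $b:\R^d\to\R^d$ is bounded and Borel. The function $\sigma:\R^d\to\R^{d\times d}$ is bounded and of class $C^\beta$ for some $\beta\in(0,2]$. This means that $\sigma$ is $\beta$-H\"older if $\beta\le1$, and has a bounded $(\beta-1)$-H\"older derivative if $\beta>1$.

\noindent\textbf{A2}\; There is $\rho>0$ such that $|\sigma(y)v|\ge\rho|v|$ for all $y,v\in\R^d$.
\smallskip

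We study the local time $L(\xi,I)$ of $t\mapsto u(t,x)$ on time intervals $I$, and its maximum $L^*(I)=\sup_\xi L(\xi,I)$. Boufoussi and Nachit \cite{BN} treated smooth coefficients with bounded derivatives of all orders. For $d\le3$ they proved that $L$ is jointly continuous, lies in $H^\alpha(\R^d)$ for $\alpha<(4-d)/2$, and is H\"older in time of every order below $1-d/4$. For $d\ge4$ they excluded a local time that is square integrable in $(\omega,\xi)$. They expressed the belief that these results are sharp. Besov regularity was later obtained in \cite{BN2}. Sottinen, S\"onmez and Viitasaari \cite{SSV} gave upper bounds with logarithmic corrections, whose powers are in general not optimal, for a class of non-Gaussian processes. Friesen \cite{Fr} studied occupation measures of Volterra processes with H\"older coefficients.

Finer results are available for Gaussian processes. The exact local and uniform moduli of the maximal Brownian local time are due to Kesten \cite{Ke} and Perkins \cite{Pe}. Bounds of the right order for Gaussian fields, including the linear heat equation, are in \cite{Xi,LX2}, and laws of the iterated logarithm for fractional Brownian local times are in \cite{BMX,CLRS}.

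Our main theorem gives the laws of Kesten and Perkins for \eqref{SHE}. For $d\le 3$ put
\[
\nu=1-\frac d4,\qquad \varphi_1(r)=r^\nu\Big(\log\frac1r\Big)^{d/4},\qquad \varphi_2(r)=r^\nu\Big(\log\log\frac1r\Big)^{d/4},\qquad \kappa_d=\Big(\frac{\pi}{\theta_d}\Big)^{d/4},
\]
where $\theta_d\in(0,\infty)$ is the large deviation constant of fractional Brownian local time recalled in \eqref{CLRS}.

\begin{thm}\label{main}
Assume \textbf{A1} and \textbf{A2}, and fix $x\in(0,1)$.
\begin{description}
\item[(i)] If $d\ge4$, then almost surely $\{u(t,x):t\ge0\}$ has Lebesgue measure zero. Hence there is no local time on any non-trivial interval.
\item[(ii)] If $d\le3$, then almost surely $u(\cdot,x)$ has a local time $L(\xi,[0,t])$ that is jointly continuous in $(\xi,t)$. It belongs to $C^\gamma(\R^d)\cap H^\gamma(\R^d)$ for all $t$ and all $0<\gamma<\beta\wedge\frac{4-d}2$. If $\beta>\frac{4-d}2$, then for each $t>0$, almost surely $L(\cdot,[0,t])\notin H^{(4-d)/2}(\R^d)$.
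\item[(iii)] If $d\le3$, then for each $t>0$, almost surely,
\[
\limsup_{r\downarrow0}\frac{L^*([t,t+r])}{\varphi_2(r)}=\limsup_{r\downarrow0}\frac{L(u(t,x),[t,t+r])}{\varphi_2(r)}=\frac{\kappa_d}{|\det\sigma(u(t,x))|}.
\]
\item[(iv)] If $d\le3$, then almost surely, for all $0\le t_1<t_2<\infty$,
\[
\lim_{r\downarrow0}\ \sup_{t_1\le t\le t_2}\frac{L^*([t,t+r])}{\varphi_1(r)}=\max_{t_1\le t\le t_2}\frac{\kappa_d}{|\det\sigma(u(t,x))|}.
\]
\end{description}
\end{thm}

The hypotheses of \cite{BN} allow $\beta=2$. So Theorem~\ref{main} contains the main theorem of that paper and shows that both of its ranges of exponents are optimal. It also quantifies the irregularity of the paths.

\begin{cor}\label{cor}
Let $d\le3$, $x\in(0,1)$ and $T>0$. Almost surely,
\[
\liminf_{r\downarrow0}\ \inf_{t\le T}\ \sup_{h\le r}\frac{|u(t+h,x)-u(t,x)|}{(r/\log(1/r))^{1/4}}>0 .
\]
\end{cor}

The basic estimate is a local limit theorem whose constants do not depend on the past of the solution. We write $\beta_1=\beta\wedge1$, and $G$ for the Neumann heat kernel.

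\begin{thm}\label{LLT}
Let $d\ge1$. There are $c,C>0$ such that the following holds for every bounded stopping time $S$, every $h\in(0,1]$ and every $z\in[0,1]$. The conditional law of $u(S+h,z)$ given $\F_S$ has a continuous density $q$, and
\[
\sup_\xi|q(\xi)-g(\xi)|\le Ch^{-d/4+\beta_1/8}\qquad\text{a.s.}
\]
Here $g$ is a Gaussian density with mean $\int_0^1G_h(z,y)u(S,y)\,dy$ and with an $\F_S$-measurable covariance matrix whose eigenvalues lie in $[c\sqrt h,C\sqrt h]$.
\end{thm}

Part (i) of Theorem~\ref{main} comes from a result on hitting probabilities. For compact $A\subset\R^d$, define the logarithmic capacity by
\[
\frac1{\Capa_0(A)}=\inf_\mu\iint\log\big(e\vee|y-z|^{-1}\big)\,\mu(dy)\mu(dz),
\]
where $\mu$ runs over the probability measures on $A$.

\begin{thm}\label{hit}
Let either $J=\{x\}\subset(0,1)$ and $d\ge4$, or $J=[0,1]$ and $d\ge6$. For $0<t_0<T$ there is $C$ such that, for every compact $A\subset\R^d$,
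\[
\PP\{u([t_0,T]\times J)\cap A\ne\emptyset\}\le C\Capa_0(A).
\]
In particular, every point is polar.
\end{thm}

For smooth coefficients and $d=4$, respectively $d=6$, Dalang and Pu \cite{DP} proved the reverse inequality for sets $A$ in a fixed cube. In that case the hitting probability is therefore comparable to $\Capa_0(A)$, as in Kakutani's theorem for planar Brownian motion.

Polarity of points in the critical dimensions was left open in \cite{DKN,BN}. For additive noise and $d=6$ it goes back to Mueller and Tribe \cite{MT}. Dalang, Mueller and Xiao \cite{DMX} proved that almost every point is polar when $d=6$. The preprint \cite{LX1} states that all points are polar for smooth $\sigma$, on the real line, and gives a sufficient condition for polarity in terms of volumes of neighbourhoods. Its argument uses the identity $\E[X|\F^1\vee\F^2]=\E[X|\F^1]+\E[X|\F^2]-\E X$ for independent $\sigma$-fields (equation (4.2) there), which fails for a product of two independent centred variables. Our proof is independent of that work.

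Several ideas are borrowed. Freezing the coefficients over a short time to study densities is due to Fournier and Printems \cite{FP}, and was developed in \cite{DR,Ro}. The martingale splitting in Section~\ref{sec:exist} is a one-scale form of stochastic sewing \cite{Le}, which \cite{Fr} applies to occupation measures. The approximation of time increments by those of a fractional Brownian motion follows \cite{KSXZ}. The constant $\theta_d$ comes from \cite{CLRS}. We combine these tools to show that the local time on a short interval is close to a fractional Brownian one, uniformly in the level and in the interval (Proposition~\ref{inv}). For Theorem~\ref{hit} we show that at \emph{every} point of space-time, hence at a hitting point, the solution has its typical size on half of the dyadic scales.

Some questions remain. We have no closed formula for $\theta_d$, and we do not know whether the spatial exponent $\beta$ is optimal when $\beta<(4-d)/2$. We do not prove the reverse capacity bound for non-smooth $\sigma$, or a matching capacity bound above the critical dimensions.

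Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:tools} contains three estimates on the solution. Theorems~\ref{LLT} and~\ref{hit} are proved in Section~\ref{sec:dens}, and Theorem~\ref{main} in Section~\ref{sec:main}. Below, $T$ is an arbitrary finite horizon and $\|\cdot\|_p$ is the norm of $L^p(\PP)$. The letters $c,C$ denote positive constants that may depend on the coefficients and on fixed parameters such as $T,x,p,\eta,\delta,N$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Local times}

The local time of a path $X$ on $I$ is the density $L^X(\cdot,I)$, when it exists, of the occupation measure $A\mapsto\int_I\one_A(X_t)\,dt$.

Fix a real, even Schwartz function $\phi$ on $\R^d$ with $\hat\phi=1$ on $\{|v|\le1\}$ and $\hat\phi=0$ on $\{|v|\ge2\}$. For a function $f$ write $f_\lambda=\lambda^df(\lambda\,\cdot)$. Put $\psi=\phi_2-\phi$. Then $\psi_\lambda=\phi_{2\lambda}-\phi_\lambda$, and $\hat\psi_\lambda$ is supported in $\{\lambda\le|v|\le4\lambda\}$.

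Let $[\,\cdot\,]_\gamma$ be the H\"older seminorm of order $\gamma\in(0,1)$. We have $\phi_\lambda*L^X(\xi,I)=\int_I\phi_\lambda(X_t-\xi)dt$ and $|\nabla\phi_\lambda|\le C\lambda^{d+1}$. So for any two paths $X,Y$ on $I$ and any $\lambda>0$,
\begin{equation}\label{compare}
\sup_\xi\Big|L^X(\xi,I)-\int_I\phi_\lambda(Y_t-\xi)\,dt\Big|\le C\lambda^{-\gamma}[L^X(\cdot,I)]_\gamma+C\lambda^{d+1}\int_I|X_t-Y_t|\,dt .
\end{equation}

We write $\E_S$ and $\PP_S$ for conditioning on $\F_S$. The next lemma is a form of Kac's moment formula.

\begin{lem}\label{kac}
Let $d\le3$. Let $Y\ge0$ be measurable and adapted, with $\E_sY_t\le A(t-s)^{-d/4}$ for $0\le s<t\le T$, where $A$ is a constant. Then $\|\int_IY_t\,dt\|_n\le CA\,n^{d/4}|I|^\nu$ for all intervals $I\subset[0,T]$ and integers $n\ge1$.
\end{lem}

\begin{proof}
Let $t_0=\inf I<t_1<\dots<t_n$. Successive conditioning gives $\E\prod_jY_{t_j}\le A^n\prod_j(t_j-t_{j-1})^{-d/4}$. Hence the $n$-th moment is at most $n!\,(A\Gamma(\nu)|I|^\nu)^n/\Gamma(1+n\nu)$. Apply Stirling's formula.
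\end{proof}

\subsection{The stochastic heat equation}\label{sec:she}

Let $p_t(z)=(4\pi t)^{-1/2}e^{-z^2/4t}$ for $t>0$, and $p_t=0$ for $t\le0$. With $e_0=1$ and $e_j=\sqrt2\cos(\pi j\,\cdot)$,
\[
G_t(z,y)=\sum_{n\in\mathbb Z}\big[p_t(z-y-2n)+p_t(z+y-2n)\big]=\sum_{j\ge0}e^{-\pi^2j^2t}e_j(z)e_j(y).
\]
Let $W$ be a white noise with respect to a filtration $(\F_t)$ satisfying the usual conditions. A solution of \eqref{SHE} is a continuous adapted field such that, for all $t\ge0$,
\[
u(t,z)=\int_0^t\!\!\int_0^1G_{t-r}(z,y)\big[\sigma(u(r,y))W(dr,dy)+b(u(r,y))\,dy\,dr\big],
\]
in the sense of Walsh \cite{Wa}. Our results hold for every such solution, weak or strong; uniqueness is never used. The formula extends $u(t,\cdot)$ to an even, $2$-periodic function on $\R$, and $\int_0^1G_h(z,y)u(t,y)dy=p_h*u(t,\cdot)(z)$.

We use three standard bounds. First, $c\sqrt h\le\int_0^h\int_0^1G_r(z,y)^2dy\,dr\le C\sqrt h$ for $h\le1$. Next, since $\sigma$ and $b$ are bounded, for $s,t\le T$,
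\begin{equation}\label{holder}
\|u(t,y)-u(s,z)\|_p\le C(|t-s|^{1/4}+|y-z|^{1/2}).
\end{equation}
Finally, the drift part $D$ of $u$ satisfies
\begin{equation}\label{drift}
|D(t,y)-D(s,z)|\le C(|t-s|^{1/2}+|y-z|).
\end{equation}

Let $S$ be a bounded stopping time. The shifted noise $W^S$ is a white noise independent of $\F_S$. By the semigroup property, $u(S+h,z)=m(h,z)+V(h,z)$, where $m(h,z)=p_h*u(S,\cdot)(z)$ is $\F_S$-measurable and
\[
V(h,z)=\int_0^h\!\!\int_0^1G_{h-r}(z,y)\big[\sigma(u(S+r,y))W^S(dr,dy)+b(u(S+r,y))\,dy\,dr\big].
\]
We freeze $\sigma$ along the heat flow $m$, and set
\begin{align*}
V_1(h,z)&=\int_0^h\!\!\int_0^1G_{h-r}(z,y)\,\sigma(m(r,y))\,W^S(dr,dy),\\
V_2(h,z)&=\int_0^h\!\!\int_0^1G_{h-r}(z,y)\,\nabla\sigma(m(r,y))[V_1(r,y)]\,W^S(dr,dy)\qquad(\text{if }\beta>1).
\end{align*}
Given $\F_S$, the vector $V_1(h,z)$ is centred Gaussian. By \textbf{A1} and \textbf{A2}, its covariance $Q$ has eigenvalues in $[c\sqrt h,C\sqrt h]$. Given $\F_S$, the vector $V_2(h,z)$ is a double Wiener integral.

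Write $\|\cdot\|_{p,S}=(\E_S|\cdot|^p)^{1/p}$. The conditional Burkholder and Minkowski inequalities give, successively, for $h\le1$,
\begin{equation}\label{freeze}
\|V\|_{p,S}\le Ch^{1/4},\qquad\|V-V_1\|_{p,S}\le Ch^{(1+\beta_1)/4},\qquad\|V-V_1-V_2\|_{p,S}\le Ch^{(1+\beta)/4}.
\end{equation}
Indeed, the drift contributes $O(h)$. The second bound uses $|\sigma(m+V)-\sigma(m)|\le C|V|^{\beta_1}$. The third, for $\beta>1$, uses $|\sigma(m+V)-\sigma(m)-\nabla\sigma(m)[V_1]|\le C|V|^\beta+C|V-V_1|$. The constants are deterministic and independent of $S$ and $z$.

\subsection{Fractional Brownian motion}

Adjoin independent noise to extend $W$ to a white noise on $\R\times\R$, and enlarge the filtration accordingly. For the fixed $x\in(0,1)$, put
\[
\Pi_{t,h}(s,y)=p_{t+h-s}(x-y)-p_{t-s}(x-y),\qquad B_t=\iint_{\R^2}\Pi_{0,t}\,dW .
\]
Then $B_{t+h}-B_t=\iint\Pi_{t,h}\,dW$. From $\int p_ap_{a'}=(4\pi(a+a'))^{-1/2}$ one computes $\iint\Pi_{t,h}^2=\sqrt{h/\pi}$. So $\pi^{1/4}B$ is a standard $d$-dimensional fractional Brownian motion of index $1/4$. For $0\le s<t$, the law of $B_t$ given $\F_s$ is Gaussian with covariance $\sqrt{(t-s)/2\pi}\,I_d$.

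Let $d\le3$, and let $L^0_1$ be the local time at $0$ on $[0,1]$ of a standard $d$-dimensional fractional Brownian motion of index $1/4$. By \cite[Theorem 2.1]{CLRS}, there is $\theta_d\in(0,\infty)$ such that
\begin{equation}\label{CLRS}
\lim_{a\to\infty}a^{-4/d}\log\PP\{L_1^0\ge a\}=-\theta_d .
\end{equation}
Write $\ell$ for the local time of $B$, and $\ell^*$ for its maximum over levels. Then \eqref{CLRS} says that
\begin{equation}\label{tail0}
\log\PP\{\ell(0,[0,1])>a\}\sim-(a/\kappa_d)^{4/d}\qquad(a\to\infty).
\end{equation}

\section{Three estimates on the solution}\label{sec:tools}

The first estimate concerns a single frequency band. For $0<\eta\le\beta_1/16$, $\lambda\ge1$ and $\xi\in\R^d$, set
\[
\eps_\lambda=\lambda^{-4(1-\eta)},\qquad w_{\lambda,\xi}(y)=\lambda^d\,\one\{|y-\xi|\le2\lambda^{\eta-1}\}.
\]

\begin{lem}\label{band}
Let $N\ge1$, let $S$ be a bounded stopping time, and let $0<h\le\eps_\lambda$. Put $X=u(S+h,z)$, $X^0=m(h,z)+V_1(h,z)$ and $f=\psi_\lambda(\cdot-\xi)$. Then
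\begin{equation}\label{banda}
|\E_S[f(X)-f(X^0)]|\le C\lambda^{3\eta-\beta_1}\E_Sw_{\lambda,\xi}(X)+C\lambda^{-N}.
\end{equation}
If $h=\eps_\lambda$, then also
\begin{equation}\label{bandb}
|\E_Sf(X)|\le C\lambda^{6\eta-\beta}\E_Sw_{\lambda,\xi}(X)+C\lambda^{-N}.
\end{equation}
\end{lem}

\begin{proof}
Call a quantity negligible if it is $O(\lambda^{-N})$ for every $N$, with deterministic constants. By \eqref{freeze}, $\|X-X^0\|_{p,S}\le C\lambda^{-1-\beta_1+2\eta}$ for every $p$. So, off an event of negligible conditional probability,
\[
|X-X^0|\le\lambda^{-1-\beta_1+3\eta}\le\lambda^{-1}.
\]
When this holds, $|f(X)-f(X^0)|\le C\lambda^{d-\beta_1+3\eta}$. If moreover $|X-\xi|>2\lambda^{\eta-1}$, the segment $[X,X^0]$ stays at distance at least $\lambda^{\eta-1}$ from $\xi$. There $f$ and its first two derivatives are negligible. Since $|f|\le C\lambda^d$, this proves \eqref{banda}.

Now let $h=\eps_\lambda$. On the support of $\hat f$ we have $v^\top Qv\ge c\lambda^{2\eta}$. Since $|\E_Se^{iv\cdot X^0}|=e^{-v^\top Qv/2}$, Fourier inversion shows that $\E_Sf(X^0)$ is negligible. This gives \eqref{bandb} for $\beta\le1$.

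Let $\beta>1$. Off an event of negligible conditional probability, we also have $|X-X^0-V_2|\le\lambda^{-1-\beta+4\eta}$. Taylor's formula then gives
\[
|f(X)-f(X^0)-\nabla f(X^0)\cdot V_2|\le C\lambda^{d-\beta+4\eta}+C\lambda^{d-2+6\eta}\le C\lambda^{d-\beta+6\eta},
\]
and the left side is again negligible if $|X-\xi|>2\lambda^{\eta-1}$. The exceptional event contributes a negligible amount, by the Cauchy--Schwarz inequality and $\|V_2\|_{2,S}\le C$.

It remains to bound $\E_S[\nabla f(X^0)\cdot V_2]$. For single and double Wiener integrals,
\[
\E[e^{iI_1(k)}I_2(F)]=-\langle F,k\otimes k\rangle e^{-\|k\|^2/2}.
\]
Hence $|\E_S[e^{iv\cdot X^0}V_2]|\le C\,v^\top Qv\,e^{-v^\top Qv/2}$. By Fourier inversion the remaining term is negligible.
\end{proof}

The second estimate linearizes the time increments. Let $B^R_{t,h}=\iint_{\{s>t-R\}}\Pi_{t,h}\,dW$. This vector is independent of $\F_{t-R}$.

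\begin{lem}\label{lin}
For $0<h\le R$ and $t\ge0$,
\begin{equation}\label{trunc}
\|B_{t+h}-B_t-B^R_{t,h}\|_p\le ChR^{-3/4}.
\end{equation}
If also $R\le t\le T$ and $R\le1$, then
\begin{equation}\label{lineq}
\|u(t+h,x)-u(t,x)-\sigma(u(t-R,x))B^R_{t,h}\|_p\le C\big(hR^{-3/4}+R^{(1+\beta_1)/4}\big).
\end{equation}
\end{lem}

\begin{proof}
Since $\|\partial_rp_r\|_{L^2(\R)}=Cr^{-5/4}$, we have $\iint_{\{s\le t-R\}}\Pi_{t,h}^2\le Ch^2R^{-3/2}$. This gives \eqref{trunc}.

Because $0<x<1$, the maps
\[
r\mapsto(G_r(x,\cdot)-p_r(x-\cdot))\one_{[0,1]},\qquad r\mapsto p_r(x-\cdot)\one_{[0,1]^c},
\]
extended by $0$ to $r\le0$, are Lipschitz from $(-\infty,T+1]$ to $L^2(\R)$. So we may replace $G$ by $p$ in the stochastic part of the increment of $u$, and restrict $B^R_{t,h}$ to $y\in[0,1]$, at a cost $O(h)$ in $L^p$. The drift contributes $O(h^{1/2})$ by \eqref{drift}. The noise before time $t-R$ contributes $O(hR^{-3/4})$. What is left is
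\[
\int_{t-R}^{t+h}\!\!\int_0^1\Pi_{t,h}(s,y)\big[\sigma(u(s,y))-\sigma(u(t-R,x))\big]W(ds,dy).
\]
By \eqref{holder}, its squared $L^p$ norm is at most
\[
C\int_0^{2R}\!\!\int_\R p_r(y)^2(R^{\beta_1/2}+|y|^{\beta_1})\,dy\,dr\le CR^{(1+\beta_1)/2}.\qedhere
\]
\end{proof}

The third estimate controls all dyadic scales at all points simultaneously. Let $\varpi$ be a probability measure on $[\frac14,1]\times[0,1]$. Define
\[
Z_k(t,y;a,\zeta)=2^{k/2}\big[p_{a4^{-k}}*u(t,\cdot)(y+\zeta2^{-k})-u(t,y)\big],\qquad\Sigma_n(t,y)=\sum_{k=1}^n\int|Z_k|\,\varpi(da,d\zeta).
\]

\begin{lem}\label{scales}
There is $K_0$ such that $\PP\{\sup_{[0,T]\times[0,1]}\Sigma_n>K_0n\}\le Ce^{-n}$ for all $n\ge1$.
\end{lem}

\begin{proof}
Fix $t,y,a,\zeta$. By \eqref{drift}, $Z_k=M_k+O(2^{-k/2})$, where
\begin{gather*}
M_k=\int_0^t\!\!\int_0^1F_k(t-r,z)\sigma(u(r,z))W(dr,dz),\\
F_k(r,z)=2^{k/2}\big[G_{r+a4^{-k}}(y+\zeta2^{-k},z)-G_r(y,z)\big].
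\end{gather*}
The coefficient of $e_j$ in $F_k(r,\cdot)$ is at most $Ce^{-\pi^2j^2r}2^{k/2}(1\wedge j2^{-k})$ in absolute value, and it vanishes for $j=0$. Moreover $\sum_{k\le n}2^{k/2}(1\wedge j2^{-k})\le C(j\wedge2^n)^{1/2}$. So for every choice of signs,
\[
\int_0^\infty\!\!\int_0^1\Big(\sum_{k\le n}\pm F_k\Big)^2dz\,dr\le C\sum_{j\ge1}\frac{j\wedge2^n}{j^2}\le Cn .
\]
As $\sigma$ is bounded, each signed sum $\sum_{k\le n}\sum_{l\le d}\pm M_k^l$ of coordinates is the terminal value of a continuous martingale with bracket at most $Cn$. Its exponential therefore has mean at most $e^{Cn}$. Summing over the $2^{nd}$ choices of signs gives $\E\exp\sum_{k\le n}|Z_k|\le e^{Cn}$. By Jensen's inequality, $\E e^{\Sigma_n(t,y)}\le e^{Cn}$.

By \eqref{holder} and Kolmogorov's theorem, $u$ is $\frac18$-H\"older on $[0,T]\times\R$, with a constant $\Xi\in L^4(\PP)$. So $\sup\Sigma_n$ exceeds the maximum of $\Sigma_n$ over a grid of mesh $2^{-8n}$ by at most $C\Xi2^{-n/2}$. The probability in the lemma is thus at most $C2^{16n}e^{Cn-(K_0-1)n}+C2^{-2n}$. Take $K_0$ large.
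\end{proof}

\section{Proofs of Theorems \ref{LLT} and \ref{hit}}\label{sec:dens}

\subsection{The conditional density}

\begin{proof}[Proof of Theorem \ref{LLT}]
Let $\mu$ be the conditional law of $X=u(S+h,z)$, and let $g$ be the conditional density of $m(h,z)+V_1(h,z)$. Take $\eta=\beta_1/(16+2d)$. Put $\lambda_j=2^jh^{-1/4}$ and $M_j=\|\phi_{\lambda_j}*\mu\|_\infty$.

Choose a Schwartz function $\chi\ge\one_{\{|y|\le1\}}$ with $\hat\chi$ supported in the unit ball. For $\lambda=\lambda_j$ we have $\chi_\lambda*\mu=\chi_\lambda*\phi_\lambda*\mu$. So every ball of radius $1/\lambda$ has $\mu$-measure at most $C\lambda^{-d}M_j$. A covering argument gives $\E_Sw_{\lambda,\xi}(X)\le C\lambda^{d\eta}M_j$. Also, by Fourier inversion,
\begin{equation}\label{gband}
\|\psi_{\lambda_j}*g\|_\infty\le C\lambda_j^de^{-c\lambda_j^2\sqrt h}=Ch^{-d/4}2^{jd}e^{-c4^j}.
\end{equation}
We claim that
\begin{equation}\label{boot}
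\|\psi_{\lambda_j}*(\mu-g)\|_\infty\le C\lambda_j^{-\beta_1/2}M_j+C\lambda_j^{-1}.
\end{equation}
By continuity it suffices to check this at rational $\xi$. If $h\le\eps_{\lambda_j}$, it follows from \eqref{banda}. If $h>\eps_{\lambda_j}$, apply \eqref{bandb} at the stopping time $S+h-\eps_{\lambda_j}$ and take $\E_S$. In this case $\lambda_j^2\sqrt h\ge\lambda_j^{2\eta}$, so \eqref{gband} is $O(\lambda_j^{-1})$. The claim follows.

Now \eqref{gband} and \eqref{boot} give
\[
M_{j+1}\le(1+C\lambda_j^{-\beta_1/2})M_j+Ch^{-d/4}2^{jd}e^{-c4^j}+C\lambda_j^{-1}.
\]
Trivially $M_0\le Ch^{-d/4}$. Hence $\sup_jM_j\le Ch^{-d/4}$. Inserting this in \eqref{boot} yields
\[
\sum_{j\ge0}\|\psi_{\lambda_j}*(\mu-g)\|_\infty\le Ch^{-d/4+\beta_1/8}.
\]
Finally, by \eqref{freeze},
\[
\|\phi_{\lambda_0}*(\mu-g)\|_\infty\le C\lambda_0^{d+1}h^{(1+\beta_1)/4}=Ch^{-d/4+\beta_1/4}.
\]
Thus $\phi_{\lambda_j}*\mu$ converges uniformly. Its limit is a continuous density of $\mu$ that satisfies the stated bound.
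\end{proof}

By reflection the theorem holds for all $z\in\R$. Conditioning first at time $s\vee(t-1)$, we get for every Borel $f\ge0$,
\begin{equation}\label{dens}
\E_sf(u(t,z))\le C(t-s)^{-d/4}\|f\|_{L^1},\qquad0\le s<t\le T.
\end{equation}

\subsection{The capacity bound}

\begin{proof}[Proof of Theorem \ref{hit}]
If $J=\{x\}$, let $\varpi$ be uniform on $[\frac14,1]\times\{0\}$ and let $\mathsf m=\delta_x$. If $J=[0,1]$, let $\varpi$ be uniform on $[\frac14,1]\times[0,1]$ and let $\mathsf m$ be Lebesgue measure on $[0,2]$.

Let $\tau$ be the first $t\ge t_0$ at which $u(t,J)$ meets $A$. On $\{\tau\le T\}$, let $y^*$ be the smallest $y\in J$ with $u(\tau,y)\in A$, and put $Y=u(\tau,y^*)$. For an integer $n_0\ge1$, consider the $\F_\tau$-measurable event
\[
E=\{\tau\le T,\ \Sigma_n(\tau,y^*)\le K_0n\text{ for all }n\ge n_0\}.
\]
By Lemma~\ref{scales},
\begin{equation}\label{hitE}
\PP\{\tau\le T\}\le\PP(E)+Ce^{-n_0}.
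\end{equation}

Fix $\xi\in\R^d$ and $\varrho>0$, and set
\[
O=\varrho^{-d}\int_{t_0}^{T+1}\!\!\int\one\{|u(t,z)-\xi|\le\varrho\}\,\mathsf m(dz)\,dt .
\]
By \eqref{dens}, $\E O\le C$. We next bound $\E_\tau O$ from below on $E$.

Let $n$ be the largest integer with $2^{-n/2}\ge|Y-\xi|\vee\varrho$, and suppose that $n\ge n_0$. Call $(k,a,\zeta)$ good if $1\le k\le n$ and $|Z_k(\tau,y^*;a,\zeta)|\le2K_0$. By Markov's inequality, the good triples have mass at least $n/2$ for the product of counting measure and $\varpi$.

To a good triple associate $h=a4^{-k}$ and $z=y^*+\zeta2^{-k}$. Consider the Gaussian density $g$ of Theorem~\ref{LLT} at the stopping time $\tau\wedge T$. Its mean is within $(2K_0+1)2^{-k/2}$ of $\xi$, and its covariance is of order $2^{-k}$. Hence $g\ge c2^{kd/2}$ on the ball of radius $\varrho$ about $\xi$. By Theorem~\ref{LLT}, there is a constant $k_0$ such that for $k>k_0$,
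\[
\varrho^{-d}\,\PP_\tau\{|u(\tau+h,z)-\xi|\le\varrho\}\ge c2^{kd/2}.
\]
Here the theorem is applied to each deterministic pair $(h,z)$, on the $\F_\tau$-measurable event that this pair comes from a good triple. We then integrate by Fubini's theorem.

The change of variables $(a,\zeta)\mapsto(h,z)$ has Jacobian $4^{-k}$ if $J=\{x\}$, and $8^{-k}$ if $J=[0,1]$. By the assumption on $d$, its product with $2^{kd/2}$ is at least $1$. Different values of $k$ give non-overlapping ranges of $h$. Therefore $\E_\tau O\ge c(n/2-k_0)$ on $E\cap\{n\ge n_0\}$.

On all of $E$ we thus have $n\le C\,\E_\tau O+2k_0+n_0$. Take expectations and let $\varrho\downarrow0$. This gives
\[
\E\big[\one_E\log(e\vee|Y-\xi|^{-1})\big]\le C_1+C_1n_0\PP(E)\qquad\text{for all }\xi\in\R^d,
\]
with $C_1$ independent of $A$, $\xi$ and $n_0$. If $\PP(E)>0$, integrate $\xi$ against the law of $Y$ given $E$, which is carried by $A$. We obtain
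\[
\PP(E)/\Capa_0(A)\le C_1+C_1n_0\PP(E).
\]

If $\Capa_0(A)=0$, this forces $\PP(E)=0$ for every $n_0$, and \eqref{hitE} gives $\PP\{\tau\le T\}=0$. If $\Capa_0(A)>1/(2C_1)$, the claim is trivial. Otherwise take $n_0=\lfloor1/(2C_1\Capa_0(A))\rfloor$. Then $\PP(E)\le2C_1\Capa_0(A)$ and $e^{-n_0}\le C\Capa_0(A)$, and \eqref{hitE} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{Singularity when $d\ge4$}

A point has zero capacity. By Theorem~\ref{hit}, $\PP\{u(t,x)=\xi\text{ for some }t>0\}=0$ for every $\xi$. Integrating over $\xi$ shows that the range has Lebesgue measure zero almost surely. The range carries every occupation measure, so (i) follows.

\subsection{Existence and continuity when $d\le3$}\label{sec:exist}

From now on $d\le3$. In this subsection $X$ is either $u(\cdot,x)$ or $B$. Both satisfy \eqref{dens} and \eqref{bandb} at deterministic times. For $B$ this holds with $\beta=2$, because its conditional laws are Gaussian. Put $\gamma_0=\beta\wedge2\nu$ and
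\[
\Delta_\lambda(\xi,I)=\int_I\psi_\lambda(X_t-\xi)\,dt .
\]

\begin{prop}\label{exist}
For each $\delta>0$ there is a random variable $K$, with moments of all orders, such that
\begin{equation}\label{blocks}
\sup_\xi|\Delta_\lambda(\xi,I)|\le K\lambda^{\delta-\gamma_0}|I|^{\nu-\gamma_0/4}
\end{equation}
for all $\lambda\in\{1,2,4,\dots\}$ and all intervals $I\subset[0,T]$. The process $X$ has a jointly continuous local time. For each $\gamma\in(0,\gamma_0)$ and $\delta>0$ there is another such $K$ for which, for all $I\subset[0,T]$,
\begin{equation}\label{space}
\|L^X(\cdot,I)\|_{C^\gamma}\le K|I|^{\nu-\gamma/4-\delta}.
\end{equation}
Moreover, for all $\xi$, $I\subset[0,T]$ and $a>0$,
\begin{equation}\label{crude}
\PP\{L^X(\xi,I)>a|I|^\nu\}\le Ce^{-ca^{4/d}}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: fixed $\xi$ and $I$.} Let $I=[s,s+r]$ with $r\ge\lambda^{-4}$. Write $f=\psi_\lambda(\cdot-\xi)$ and $\eps=\eps_\lambda$. For $f'\ge0$, Lemma~\ref{kac} applies with $A=C\|f'\|_{L^1}$ both to $f'(X_t)$ and to $\E_tf'(X_{t+\eps})$. In particular, the integral of $f(X_t)$ over $I\cap[s,s+\eps]$ has $L^p$ norm at most
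\[
C(\eps\wedge r)^\nu\le C\lambda^{2\eta-2\nu}r^{\nu/2}.
\]

On the rest $I'$ of $I$, write $f(X_t)=P_t+U_t$ with $P_t=\E_{t-\eps}f(X_t)$. We have $\|w_{\lambda,\xi}\|_{L^1}\le C\lambda^{3\eta}$. So \eqref{bandb} and Lemma~\ref{kac} give
\[
\Big\|\int_{I'}P_t\,dt\Big\|_p\le C\lambda^{9\eta-\beta}r^\nu .
\]

Let $M_i$ be the integral of $U_t$ over $I'\cap[s+i\eps,s+(i+1)\eps]$, for $i\ge1$. It is $\F_{s+(i+1)\eps}$-measurable, and $\E_{s+(i-1)\eps}M_i=0$. So the $M_i$ with $i$ even, and those with $i$ odd, are martingale differences. Also $|M_i|\le C\eps\lambda^d$, and $\|\sum_i|M_i|\|_p\le Cr^\nu$ by Lemma~\ref{kac}. Burkholder's inequality gives, for $p\ge2$,
\[
\Big\|\sum_iM_i\Big\|_p\le C\Big\|\sum_iM_i^2\Big\|_{p/2}^{1/2}\le C(\eps\lambda^dr^\nu)^{1/2}=C\lambda^{2\eta-2\nu}r^{\nu/2}.
\]
Since $\lambda^{-2\nu}r^{\nu/2}=r^\nu(\lambda r^{1/4})^{-2\nu}$ and $\lambda r^{1/4}\ge1$, these three bounds imply
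\begin{equation}\label{step1}
\|\Delta_\lambda(\xi,I)\|_p\le C\lambda^{9\eta-\gamma_0}r^{\nu-\gamma_0/4}.
\end{equation}

\emph{Step 2: the supremum.} Let $K_\lambda$ be the supremum over $\xi$ and $I$ of
\[
\frac{|\Delta_\lambda(\xi,I)|}{\lambda^{-\gamma_0}|I|^{\nu-\gamma_0/4}}.
\]
If $|I|\le4\lambda^{-4}$, the bound $|\Delta_\lambda|\le C|I|\lambda^d$ shows that this ratio is at most $C$. For longer intervals the denominator is at least $\lambda^{-3}$.

The function $\Delta_\lambda$ is $C\lambda^4$-Lipschitz in $\xi$ and in the endpoints of $I$. So for $|\xi|\le2\lambda$ we may restrict these variables to a grid of mesh $\lambda^{-7}$, at the cost of constants. This leaves $O(\lambda^{38})$ choices. For $|\xi|>2\lambda$ the ratio is at most $C$ if $\sup_{[0,T]}|X|\le\lambda$, and at most $C\lambda^6$ in any case. As $\sup_{[0,T]}|X|$ has all moments, \eqref{step1} gives
\[
\|K_\lambda\|_p\le C\lambda^{9\eta+38/p}.
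\]
Taking $\eta$ small and $p$ large, and summing $\lambda^{-\delta}K_\lambda$ over dyadic $\lambda$, proves \eqref{blocks}.

\emph{Step 3: the local time.} By \eqref{blocks}, $\int_I\phi_\lambda(X_t-\xi)dt$ converges uniformly in $(\xi,I)$ as $\lambda\to\infty$ dyadically. The limit is a jointly continuous density of the occupation measure.

Choose a dyadic $\lambda_0\ge1$ comparable to $|I|^{-1/4}$. We may assume $\delta<\gamma_0-\gamma$. Bernstein's inequality gives
\[
\|L^X(\cdot,I)\|_{C^\gamma}\le C|I|\lambda_0^{d+\gamma}+C\sum_{\lambda\ge\lambda_0}\lambda^\gamma\|\Delta_\lambda(\cdot,I)\|_\infty ,
\]
and \eqref{space} follows from \eqref{blocks}. Finally, Lemma~\ref{kac} for non-negative mollifiers and Fatou's lemma give $\|L^X(\xi,I)\|_n\le Cn^{d/4}|I|^\nu$ for all $n$. This implies \eqref{crude}.
\end{proof}

The function $L(\cdot,[0,t])$ has compact support and lies in $C^\gamma$ for all $\gamma<\gamma_0$. It therefore lies in $H^\gamma$ for all $\gamma<\gamma_0$. This proves the first two assertions of (ii).

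\subsection{The critical Sobolev index}

Assume $\beta>2\nu$, so that $\gamma_0=2\nu$. Fix $t>0$ and let $X=u(\cdot,x)$. Write $\eps=\eps_\lambda$, with $\eta$ small. Put $\Psi_\lambda=\psi_\lambda*\psi_\lambda$. Then
\[
\|\Delta_\lambda(\cdot,[0,t])\|_{L^2(\R^d)}^2=2\iint_{0\le s<s'\le t}\Psi_\lambda(X_{s'}-X_s)\,ds\,ds'=2(\mathcal A_\lambda+\mathcal B_\lambda),
\]
where $\mathcal A_\lambda$ is the integral over $s'-s>\eps$ and $\mathcal B_\lambda$ is the rest. We use the following elementary fact twice. If $\|Y_s\|_2\le M$ for all $s$, and $\E Y_sY_{s'}=0$ for $|s-s'|>2R$, then $\|\int_0^tY_sds\|_2\le CM\sqrt R$.

First, $\mathcal A_\lambda=\int_\eps^tY_s\,ds$ with
\[
Y_s=\int\psi_\lambda(X_s-\xi)\,\Delta_\lambda(\xi,[0,s-\eps])\,d\xi .
\]
The second factor is $\F_{s-\eps}$-measurable. Its $L^1(d\xi)$ norm is at most $C$. By \eqref{blocks}, its supremum over $\xi$ has $L^2(\PP)$ norm at most $C\lambda^{\eta-2\nu}$. Hence $\|Y_s\|_2\le C\lambda^{\eta-2\nu}$, and \eqref{bandb} gives $\|\E_{s-\eps}Y_s\|_2\le C\lambda^{10\eta-\beta-2\nu}$. Applying the elementary fact to $Y_s-\E_{s-\eps}Y_s$, we obtain
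\[
\|\mathcal A_\lambda\|_2\le C\lambda^{10\eta-\beta-2\nu}+C\lambda^{3\eta-2-2\nu}=o(\lambda^{-4\nu})
\]
for small $\eta$, because $2\nu<\beta\le2$.

Next let $R=\lambda^{-4+16\eta}$ and $Y_s'=\int_0^\eps\Psi_\lambda(X_{s+h}-X_s)\,dh$. Then $|Y'_s|\le C\eps\lambda^d=C\lambda^{4\eta-4\nu}$. By the elementary fact,
\[
\mathcal B_\lambda=\int_R^{t-\eps}\E_{s-R}Y_s'\,ds+o(\lambda^{-4\nu})\qquad\text{in }L^2(\PP).
\]
For $h\le\eps$, the right side of \eqref{lineq} is at most $C\lambda^{-1-8\eta}$. So replacing $X_{s+h}-X_s$ by $AB^R_{s,h}$, where $A=\sigma(X_{s-R})$, changes $Y_s'$ by $O(\lambda^{-4\nu-4\eta})$ in $L^2(\PP)$. The coordinates of $B^R_{s,h}$ have a common variance $\mathsf v\le\sqrt h$, and
\[
\E_{s-R}\Psi_\lambda(AB^R_{s,h})=(2\pi)^{-d}\int\hat\psi(v/\lambda)^2e^{-\mathsf v|A^\top v|^2/2}\,dv .
\]
This is non-negative for all $h$, and at least $c\lambda^d$ for $h\le\lambda^{-4}$. Its integral over $h\in[0,\eps]$ is therefore at least $c\lambda^{-4\nu}$.

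We conclude that, for some $c>0$,
\[
\PP\big\{\lambda^{4\nu}\|\psi_\lambda*L(\cdot,[0,t])\|_{L^2(\R^d)}^2\ge ct\big\}\to1
\]
along dyadic $\lambda$. But $\lambda^{4\nu}\|\psi_\lambda*f\|_{L^2}^2\to0$ for every $f\in H^{2\nu}$. So $L(\cdot,[0,t])\notin H^{2\nu}$ almost surely. This completes the proof of (ii).

\subsection{Exact moduli for fractional Brownian motion}

We first show that maximizing over the level does not change the tail \eqref{tail0}.

\begin{lem}\label{tailstar}
As $a\to\infty$, $\log\PP\{\ell^*([0,1])>a\}\sim-(a/\kappa_d)^{4/d}$.
\end{lem}

\begin{proof}
Only the upper bound needs proof. Write $\ell(\xi)=\ell(\xi,[0,1])$. A centred Gaussian density is largest at the origin. Applying this to Gaussian mollifications of $\ell$, and passing to the limit by the moment bounds of Lemma~\ref{kac}, gives $\E\ell(\xi)^n\le\E\ell(0)^n$.

For $\kappa>\kappa_d$, \eqref{tail0} gives $\E\ell(0)^n\le C\kappa^n\Gamma(1+nd/4)$ for all $n$. Use Markov's inequality with $n=\lfloor\frac4d(a/\kappa)^{4/d}\rfloor$, and Stirling's formula. This yields
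\[
\sup_\xi\PP\{\ell(\xi)>a\}\le\exp\{-(1+o(1))(a/\kappa)^{4/d}\}.
\]

Let $M=\exp(\eta a^{4/d})$. By \eqref{space}, off an event of probability at most $C_pM^{-p}$, we have $\sup_{[0,1]}|B|\le M$ and $[\ell]_{1/4}\le M$. Then $\ell^*([0,1])$ is within $1$ of the maximum of $\ell$ over a deterministic set of $O(M^{5d})$ points. Hence
\[
\PP\{\ell^*([0,1])>a+1\}\le CM^{5d}e^{-(1+o(1))(a/\kappa)^{4/d}}+C_pM^{-p}.
\]
Choose $p$ with $p\eta>\kappa^{-4/d}$. Then let $\eta\downarrow0$ and $\kappa\downarrow\kappa_d$.
\end{proof}

\begin{prop}\label{fbm}
For each $t\ge0$, almost surely,
\begin{equation}\label{fbma}
\limsup_{r\downarrow0}\frac{\ell^*([t,t+r])}{\varphi_2(r)}=\limsup_{r\downarrow0}\frac{\ell(B_t,[t,t+r])}{\varphi_2(r)}=\kappa_d .
\end{equation}
Almost surely, for all $0\le t_1<t_2$,
\begin{equation}\label{fbmb}
\lim_{r\downarrow0}\sup_{t_1\le t\le t_2}\frac{\ell^*([t,t+r])}{\varphi_1(r)}=\kappa_d .
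\end{equation}
\end{prop}

\begin{proof}
By monotonicity in the interval, it is enough to prove \eqref{fbmb} for fixed rational $t_1,t_2$. By scaling and stationarity of increments, the field $\xi\mapsto r^{-\nu}\ell(B_t+r^{1/4}\xi,[t,t+r])$ has the law of $\ell(\cdot,[0,1])$.

\emph{Upper bounds.} Let $r_n=(1+\eta)^{-n}$ and $\alpha=(1+\eta)^{4/d}>1$. By Lemma~\ref{tailstar}, for an interval $I$ of length $r_n$,
\[
\PP\{\ell^*(I)>(1+\eta)\kappa_d\varphi_2(r_n)\}=n^{-\alpha+o(1)},\qquad\PP\{\ell^*(I)>(1+\eta)\kappa_d\varphi_1(r_n)\}=r_n^{\alpha+o(1)}.
\]
Every $[t,t+r]$ with $t\le t_2$ and $r\le r_{n+1}$ lies in one of the $O(1/r_n)$ intervals $[i\eta r_{n+1},i\eta r_{n+1}+r_n]$. The Borel--Cantelli lemma, monotonicity in $r$ and $\eta\downarrow0$ give both upper bounds.

\emph{Independent approximations.} Let $0\le R'<r<R$. For $h\le r$, let $\tilde B_h$ be the integral of $\Pi_{t,h}$ against the noise on $\{R'<|s-t|<R\}\times\R$. We have $\iint_{\{|s-t|\le R'\}}\Pi_{t,h}^2\le C\sqrt{R'}$. Together with \eqref{trunc}, this gives
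\[
\|B_{t+h}-B_t-\tilde B_h\|_p\le Cr^{1/4}\omega,\qquad\omega=(r/R)^{3/4}+(R'/r)^{1/4}.
\]
Suppose $\omega\le1$. Put $\lambda=\omega^{-1/(d+2)}$ and $\Lambda=\int_0^1\phi_\lambda(r^{-1/4}\tilde B_{rs})\,ds$. Apply \eqref{compare} and \eqref{space} to the rescaled path, with $\gamma=1/4$. This gives, for every $p$,
\begin{equation}\label{Lambda}
\PP\big\{|r^{-\nu}\ell(B_t,[t,t+r])-\Lambda|>1\big\}\le C_p\,\omega^{p/(4d+8)} .
\end{equation}
Variables $\Lambda$ built from disjoint time windows are independent.

\emph{Lower bound in \eqref{fbma}.} Take $r=r_n=\exp(-n^{1+\eta})$, $R=\sqrt{r_nr_{n-1}}$ and $R'=\sqrt{r_nr_{n+1}}$. The corresponding variables $\Lambda_n$ are independent. Since $\omega\le Ce^{-cn^\eta}$, the probabilities \eqref{Lambda} are $O(n^{-2})$. Let $a_n=\kappa_d((1-\eta)\log n)^{d/4}$. By \eqref{tail0},
\[
\PP\{\Lambda_n>a_n-1\}\ge n^{-1+\eta+o(1)}.
\]
By the two Borel--Cantelli lemmas, $r_n^{-\nu}\ell(B_t,[t,t+r_n])>a_n-2$ infinitely often. As $\log\log(1/r_n)=(1+\eta)\log n$, letting $\eta\downarrow0$ gives the bound.

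\emph{Lower bound in \eqref{fbmb}.} Take $r=1/n$, $R=r^{1-\eta}$ and $R'=0$. Use the points $t=t_1+2iR$ of $[t_1,t_2]$, whose number is of order $n^{1-\eta}$. The corresponding variables $\Lambda$ are independent, and the probabilities \eqref{Lambda} are $O(n^{-3})$. Let $a_n=\kappa_d((1-2\eta)\log n)^{d/4}$. Each $\Lambda$ exceeds $a_n-1$ with probability at least $n^{-1+2\eta+o(1)}$. Hence
\[
\PP\Big\{\sup_{t_1\le t\le t_2}\ell^*([t,t+1/n])\le(a_n-2)n^{-\nu}\Big\}\le\exp(-n^{\eta+o(1)})+Cn^{-2}.
\]
Conclude by the Borel--Cantelli lemma, monotonicity in $r$, and $\eta\downarrow0$.
\end{proof}

\subsection{Exact moduli for the solution}

Write $X_t=u(t,x)$ and $A_t=\sigma(X_t)$. Fix $\gamma\in(0,\beta\wedge\frac12)$, so that \eqref{space} applies to both $X$ and $B$.

\begin{prop}\label{inv}
For $0<\eta\le\beta_1/16$ there is $c>0$ with the following property. Almost surely, for all small $r$ and all $t\in[r^{1-\eta},T]$,
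\[
\sup_{\xi\in\R^d}\Big|L(X_t+A_t\xi,[t,t+r])-\frac{\ell(B_t+\xi,[t,t+r])}{|\det A_t|}\Big|\le r^{\nu+c}.
\]
\end{prop}

\begin{proof}
Let $r$ be small and dyadic, and put $R=(r/2)^{1-\eta}$. By \eqref{holder}, $\|A_t-A_{t-R}\|_p\le CR^{\beta_1/4}$. With Lemma~\ref{lin}, this gives $c_1>0$, independent of $p$, such that
\[
\|X_{t+h}-X_t-A_t(B_{t+h}-B_t)\|_p\le Cr^{1/4+3c_1},\qquad t\in[R,T],\ h\le r .
\]
Apply Markov's inequality and the Borel--Cantelli lemma, with $(t,h)$ in a grid of mesh $r^M$. Almost surely, for small dyadic $r$, the expression inside the norm is at most $r^{1/4+2c_1}$ on the grid. The paths of $X$, $A$ and $B$ are H\"older continuous of fixed positive orders. So if $M$ is large, then almost surely, for all small $r$, dyadic or not,
\[
\sup_{r^{1-\eta}\le t\le T}\ \sup_{h\le r}|X_{t+h}-X_t-A_t(B_{t+h}-B_t)|\le r^{1/4+c_1}.
\]

On $I=[t,t+r]$, consider the path $Y_s=X_t+A_t(B_s-B_t)$. Its local time at $X_t+A_t\xi$ is $|\det A_t|^{-1}\ell(B_t+\xi,I)$. By \eqref{space} and \textbf{A2}, both $L(\cdot,I)$ and $L^Y(\cdot,I)$ have $\gamma$-H\"older seminorm at most $Kr^{\nu-\gamma/4-\delta}$, with $K$ independent of $t$ and $r$. Use \eqref{compare} for the pairs $(X,Y)$ and $(Y,Y)$, with $\lambda=r^{-1/4-c_1/(d+2)}$. This gives
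\[
\|L(\cdot,I)-L^Y(\cdot,I)\|_\infty\le CKr^{\nu+\gamma c_1/(d+2)-\delta}+Cr^{\nu+c_1/(d+2)}.
\]
Take $\delta<\gamma c_1/(d+2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii) and (iv)]
Part (iii) follows from Proposition~\ref{inv} and \eqref{fbma}.

For (iv), cut $[t_1,t_2]$ into finitely many intervals on which the continuous function $|\det A_t|^{-1}$ is nearly constant. Applying \eqref{fbmb} on each of them gives
\[
\lim_{r\downarrow0}\sup_{t_1\le t\le t_2}\frac{\ell^*([t,t+r])}{|\det A_t|\,\varphi_1(r)}=\max_{t_1\le t\le t_2}\frac{\kappa_d}{|\det A_t|}.
\]
With Proposition~\ref{inv}, this proves (iv) for $t_1>0$. Letting $t_1\downarrow0$ gives the lower bound for $t_1=0$. It also gives the upper bound for $t_1=0$ when the supremum is restricted to $t\ge r^{1-\eta}$. It therefore suffices to prove that, almost surely,
\begin{equation}\label{origin}
\limsup_{r\downarrow0}\sup_{t\le r^{1-\eta}}\frac{L^*([t,t+r])}{\varphi_1(r)}\le C\eta^{d/4},
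\end{equation}
with $C$ independent of the small parameter $\eta$.

We may take $r$ dyadic, and consider only the $O(r^{-\eta})$ intervals $I=[ir,(i+2)r]$ with $i\le r^{-\eta}$. By \eqref{holder} and $X_0=0$, almost surely $|X|\le r^{1/4-\eta}$ on all these intervals once $r$ is small. Take a grid of mesh $r^{1/4+\eta}$ in the ball of that radius. It has $O(r^{-2d\eta})$ points. By \eqref{space} with $\delta<\gamma\eta$, the quantity $L^*(I)$ exceeds the maximum of $L(\cdot,I)$ over the grid by $o(r^\nu)$, uniformly in $i$.

By \eqref{crude}, we can choose $C_2$, independent of $\eta$, such that
\[
\PP\{L(\xi,I)>C_2\eta^{d/4}\varphi_1(r)\}\le Cr^{(2d+2)\eta}.
\]
The union over intervals and grid points has probability $O(r^\eta)$. The Borel--Cantelli lemma gives \eqref{origin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\varrho=\sup_{h\le r}|X_{t+h}-X_t|$. The local time on $[t,t+r]$ has integral $r$ and vanishes outside a ball of radius $\varrho$. Hence $r\le C\varrho^dL^*([t,t+r])$. By (iv), almost surely $L^*([t,t+r])\le C\varphi_1(r)$ for all small $r$ and all $t\le T$. So $\varrho^d\ge c\,(r/\log(1/r))^{d/4}$.
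\end{proof}

\end{document}
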